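# Small triangulated manifolds with prescribed homology

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V(b)$ be the least number of vertices of a closed, simply connected combinatorial 4-manifold with second Betti number $b$. We show by an explicit construction that Kühnel's lower bound on $V(b)$ is sharp up to a constant factor:
$$(60b)^{1/3}\le V(b)\le (12+o(1))\,b^{1/3}.$$
In particular, a triangulated 4-manifold on $n$ vertices can have $\Theta(n^3)$ facets. We also extend Newman's theorem on prescribed torsion from complexes to manifolds. For fixed $k\ge1$ and any fixed, sufficiently large $d$, the smallest closed combinatorial $d$-manifold whose $k$th homology group has torsion subgroup $G$ has $\Theta((\log|G|)^{1/(k+1)})$ vertices.

## 1. Introduction

Write $A_T$ for the torsion subgroup of an abelian group $A$. The number of vertices of a simplicial complex limits both the rank and the torsion of its homology. For torsion, the basic bound is due to Kalai.

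**Theorem** (Kalai [5], in the form stated in [9]). *If $K$ is a simplicial complex on $n$ vertices and $k\ge1$, then $|H_k(K)_T|\le \sqrt{k+2}^{\binom{n-2}{k+1}}$.*

Newman [9] showed that this is sharp for every group, up to a constant factor in $n$. Each nontrivial finite abelian group $G$ equals $H_k(K)_T$ for some complex $K$ on $O_k((\log|G|)^{1/(k+1)})$ vertices. His proof builds a sparse complex and then identifies many of its vertices. These identifications destroy the vertex links, so the method gives no information about manifolds.

We ask whether manifolds can carry homology as efficiently as arbitrary complexes. For surfaces they can. The Heawood bound $\binom{n-3}{2}\ge 3(2-\chi)$ gives the exact minimum number of vertices, with three exceptions, by the work of Ringel and of Jungerman and Ringel [4]. The four-dimensional analogue of this bound is the following.

**Theorem** (Kühnel [6]). *A closed connected combinatorial 4-manifold on $n$ vertices satisfies $\binom{n-4}{3}\ge 10(\chi-2)$, with equality if and only if every three vertices span a triangle.*

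Novik and Swartz [10] proved the corresponding inequality in all even dimensions. In dimension four, equality holds for the boundary of the 5-simplex, the 9-vertex $\mathbb{CP}^2$ [7] and the 16-vertex K3 surface [1]. For large $n$ the situation is different. A 4-sphere has only $O(n^2)$ facets, and products of two surfaces reach only $\chi=\Theta(n^2)$. We know of no earlier family of triangulated 4-manifolds whose number of facets grows faster than quadratically. Our main theorem shows that the cubic bound is the true order of growth.

**Theorem 1.** *For every even $m\ge6$ there is a closed, simply connected combinatorial 4-manifold $M_m$ with $12m$ vertices, $6m^3+33m^2$ facets, and*
$$b_2(M_m)=m^3-4m^2+6m-2.$$
*Consequently $(60b)^{1/3}\le V(b)\le(12+o(1))b^{1/3}$, and the largest number of facets of a closed combinatorial 4-manifold on $n$ vertices is $\Theta(n^3)$.*

Table 1 compares the construction with Kühnel's bound.

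| $m$ | $b_2(M_m)$ | Facets | Vertices | Lower bound on vertices |
|---|---|---|---|---|
| 6 | 106 | 2,484 | 72 | 24 |
| 10 | 658 | 9,300 | 120 | 40 |
| 100 | 960,598 | 6,330,000 | 1,200 | 392 |

*Table 1: The manifolds $M_m$.*

Our second theorem treats torsion in every degree.

**Theorem 2.** *For every $k\ge1$ there is $d_0$ such that for each $d\ge d_0$ there are constants $c,C>0$ with the following property. For every nontrivial finite abelian group $G$, the least number of vertices of a closed connected combinatorial $d$-manifold $M$ with $H_k(M)_T\cong G$ lies between $c(\log|G|)^{1/(k+1)}$ and $C(\log|G|)^{1/(k+1)}$.*

The lower bounds in both theorems follow from the results quoted above.

## 2. Overview of the proof

A closed combinatorial manifold is a simplicial complex whose vertex links are PL spheres. We write $f_i$ for the number of $i$-dimensional faces and $*$ for the join. We use standard facts about PL balls and manifolds from [11]. In particular, two balls glued along a common codimension-one ball in their boundaries form a ball.

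The proof of Theorem 1 has two steps. The first produces a complex with the right number of facets and with mild singularities.

**Lemma 1.** *For every even $m\ge6$ there is a pure 4-dimensional complex $Q$ with $6m$ vertices and $6m^3$ facets such that every vertex link is obtained from a join of two cycles by replacing $m/2$ solid tori with cones over their boundaries.*

The solid tori are diagonal strips in the join. Coning off such strips is the device that Nevo, Santos and Wilson [8] used to build many triangulated 3-spheres. Here it occurs in all vertex links at once.

The singular edges of $Q$ have tori as their links. The second step removes these singularities by splitting half of the vertices into three.

**Lemma 2.** *The complex $Q$ can be modified to a closed, simply connected combinatorial 4-manifold $M_m$ with*
$$f_0=12m,\qquad f_1=\tfrac{57}{2}m^2+18m,\qquad f_4=6m^3+33m^2.$$

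*Proof of Theorem 1.* In a closed combinatorial 4-manifold, $2f_3=5f_4$. Summing the Euler characteristics of the edge links gives $3f_2-6f_3+10f_4=2f_1$. Hence
$$3f_2=2f_1+5f_4,\qquad \chi=f_0-\tfrac13f_1+\tfrac16f_4 .$$
Lemma 2 now gives $\chi(M_m)=m^3-4m^2+6m$. Since $M_m$ is simply connected, $b_2=\chi-2$.

Connected sums show that $V(b+b')\le V(b)+V(b')$, and $V(1)\le9$ by [7]. For large $b$, take the largest even $m$ with $b_2(M_m)\le b$. Then $m\le b^{1/3}+O(1)$, and the remainder $b'=b-b_2(M_m)$ is $O(b^{2/3})$. The inequality $V(b)\le12m+V(b')$ first gives $V(b)=O(b^{1/3})$ by induction. Applying it again gives $V(b)\le12b^{1/3}+O(b^{2/9})$.

Finally, $5f_4\le3f_2\le3\binom n3$ in every closed combinatorial 4-manifold. Stellar subdivisions of facets of $M_m$ give examples with $\Omega(n^3)$ facets for every large $n$. ∎

Theorem 2 follows from a statement about manifolds with boundary.

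**Lemma 3.** *Fix $k\ge1$ and a sufficiently large $d$. For every nontrivial finite abelian group $G$ there is a compact connected combinatorial $(d+1)$-manifold $W$ on $O((\log|G|)^{1/(k+1)})$ vertices such that $H_k(W)_T\cong G$ and $W$ is homotopy equivalent to a CW complex of dimension $k+1$.*

*Proof of the upper bound in Theorem 2.* Assume $d\ge2k+2$ and put $M=\partial W$. By Lefschetz duality, $H_j(W,M)$ is the cohomology of $W$ in degree $d+1-j$, with coefficients twisted by the orientation. This vanishes for $j\le k+1$. Thus $M$ is connected and $H_k(M)\cong H_k(W)$. ∎

## 3. The Initial Construction

Fix an even $m\ge6$ and put $N=2m$. The vertices of $Q$ fall into six *classes*, indexed by the edges $ab$ of the complete graph on $\{1,2,3,4\}$. A vertex of class $ab$ is a pair of odd residues $t_{ab}=-t_{ba}$ modulo $N$. Each class therefore has $m$ vertices. Two classes are *opposite* if they are disjoint edges.

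Five vertices from distinct classes form a facet of $Q$ if the following conditions hold whenever the classes involved are present:

$$t_{ab}+t_{bc}+t_{ca}=\pm1\quad\text{in }\mathbb Z/N, \tag{T}$$
$$t_{ab}\,t_{cd}\equiv\operatorname{sgn}(abcd)\pmod 4. \tag{P}$$

Here $a,b,c,d$ are distinct, and $\operatorname{sgn}$ is the sign of the permutation. Condition (T) on three classes alone defines the classical triangular embedding of $K_{m,m,m}$ in a surface. Even permutations of $\{1,2,3,4\}$ act on $Q$ and are transitive on classes. So it suffices to study the link of a vertex of class $12$.

### 3.1. The link of a vertex

Let $v$ have class $12$, and write $t=t_{12}$. Give coordinates to the vertices of the other classes as follows:

- $x=t_{13}$ (odd) or $x=t+t_{23}$ (even), for classes $13$ and $23$;
- $y=t_{14}$ (odd) or $y=t+t_{24}$ (even), for classes $14$ and $24$;
- $u=t_{34}$, for class $34$.

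Let $X$ and $Y$ be the $N$-cycles on the values of $x$ and of $y$, with consecutive residues adjacent. Let $U=\{u\in \mathbb Z/N:u\equiv t\pmod4\}$, and call the corresponding $m/2$ vertices *apexes*.

Two odd numbers have product $1$ modulo $4$ exactly when they are congruent modulo $4$. So for a facet containing $v$, the conditions become the following.

1. Two values of $x$ are adjacent in $X$, and two values of $y$ are adjacent in $Y$. This is (T) for $123$ and $124$.
2. A vertex of class $34$ is an apex. This is (P) for $12$ and $34$.
3. If $y-x$ is odd, then $y-x\notin U$. This is (P) for the other two opposite pairs.
4. If $y-x$ is even and an apex $u$ is present, then $y-x=u\pm1$. This is (T) for $134$ and $234$.

Consider the 3-sphere $X*Y$. An edge $\{x,y\}$ has *difference* $y-x$, and a tetrahedron $\{x,x+1,y,y+1\}$ has *offset* $y-x$. For $u\in U$, define the *strip* $R_u$ to be the union of the tetrahedra that contain an edge of difference $u$. These are the tetrahedra of offsets $u-1$, $u$ and $u+1$. Distinct strips have no tetrahedron in common.

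A triangle of $X*Y$ has two edges between $X$ and $Y$, with consecutive differences $\delta$ and $\delta+1$. It lies in one tetrahedron of offset $\delta$ and one of offset $\delta+1$. It is therefore a boundary triangle of $R_u$ exactly when
$$\{\delta,\delta+1\}=\{u+1,u+2\}\quad\text{or}\quad\{u-2,u-1\}.$$
By conditions 3 and 4, these are exactly the triangles that form a facet with $v$ and $u$. By condition 3, the tetrahedra of $X*Y$ that form a facet with $v$ are those lying in no strip. We conclude that

$$\operatorname{lk}(v)\text{ is obtained from }X*Y\text{ by replacing each }R_u\text{ with }u*\partial R_u. \tag{1}$$

Exactly $N^2/4=m^2$ tetrahedra lie in no strip. Thus $m^3$ facets of $Q$ omit class $34$, and $Q$ has $6m^3$ facets.

### 3.2. The strips

Write $Y[i,j]$ for the path from $i$ to $j$ in $Y$. For $x\in X$ and $u\in U$, define
$$E_{x,u}=x*Y[x+u-1,\;x+u+1].$$
This is a disk made of two triangles. Call $1,5,9\in X$ the *cut points*. They divide $X$ into arcs $X_1,X_2,X_3$, each of length at least four. Let $R_{u,i}$ be the union of the tetrahedra of $R_u$ that lie in $X_i*Y$.

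**Lemma 4.** *Each $R_{u,i}$ is a 3-ball. If $X_i\cap X_j=\{a\}$, then $R_{u,i}\cap R_{u,j}=E_{a,u}$, and these three disks are pairwise disjoint. Hence $R_u$ is a solid torus, and the three disks are meridian disks.*

*Proof.* The tetrahedra of $R_u$ containing the edge $\{x,x+1\}$ form the ball
$$P_x=\{x,x+1\}*Y[x+u-1,\;x+u+2].$$
Add these balls in order along $X_i$. After the first, the only vertices of $P_x$ already present are $x$, $x+u-1$, $x+u$ and $x+u+1$. So $P_x$ is attached along the disk $E_{x,u}$, and $R_{u,i}$ is a ball.

If $X_i$ runs from $a$ to $a'$, the vertices of $R_{u,i}$ in $Y$ run from $a+u-1$ to $a'+u+1$. Since every arc has length at least four, the statements about intersections follow. Thus $R_u$ is a cyclic union of three balls glued along disjoint disks. It is orientable because it lies in a 3-sphere, so it is a solid torus. ∎

Together with (1), this proves Lemma 1. We also need to compare the two ends of a singular edge.

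**Lemma 5.** *Let $w$ be the apex $u$ of $\operatorname{lk}(v)$. Let $R'$ be the strip with apex $v$ in the description (1) of $\operatorname{lk}(w)$. Then $\partial R'=\partial R_u$, and $E_{a,u}\subseteq R'$ for every odd $a$.*

*Proof.* Both boundaries equal the link of the edge $vw$.

An edge $\{x,y\}$ has difference $u$ exactly when the classes of $x,y,v,w$ form a 4-cycle whose labels sum to zero. Indeed, when $x$ is odd and $y$ is even,
$$y-x-u=t_{12}+t_{24}+t_{43}+t_{31},$$
and the other case is similar. This criterion is symmetric in $v$ and $w$.

Put $y=a+u$. Then $a$ has class $13$, $y$ has class $24$, and $y\pm1$ have class $14$. By condition 4, each of $y\pm1$ satisfies (T) with $a$ and $w$. Hence $y-1,a,y+1$ is a path in one of the two cycles belonging to $w$, while $y$ lies in the other. So both triangles of $E_{a,u}$ lie in the join of these cycles. They contain the edge $\{a,y\}$, so by the symmetric criterion they lie in $R'$. ∎

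## 4. The Final Construction

### 4.1. Splitting vertices

Let $S$ be the set of vertices of classes $12$, $23$ and $31$, and let $J$ be the set of remaining vertices. For $v\in S$, identify $L=\operatorname{lk}(v)$ with the model of Section 3 using a power of the 3-cycle $(123)$. Then $X\subseteq S$ and $Y\cup U\subseteq J$.

The cut points of a vertex of class $12$, $23$ or $31$ have class $31$, $12$ or $23$, respectively. In particular,

$$\text{no two vertices are cut points of each other.} \tag{2}$$

Give color $i$ to the tetrahedra of $X_i*Y$. Give a tetrahedron $u*\tau$ of $L$ the color of the tetrahedron of $R_u$ containing $\tau$. Let $L_i$ be the subcomplex of $L$ generated by the tetrahedra of color $i$.

Suppose $X_i\cap X_j=\{a\}$. By Lemma 4, the intersection $D_{ij}=L_i\cap L_j$ is obtained from $a*Y$ by replacing each $E_{a,u}$ with $u*\partial E_{a,u}$. Thus $D_{ij}$ is a disk with boundary $Y$. It has $N+2|U|=3m$ triangles, and its only vertex in $S$ is $a$. Two such disks meet only in $Y$ and in the apexes, which are isolated points of the intersection.

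To *split* $v$ is to replace $v*L$ with
$$\bigcup_i v_i*L_i\;\cup\;\bigcup_{i<j}\{v_i,v_j\}*D_{ij}\;\cup\;\{v_1,v_2,v_3\}*Y, \tag{3}$$
where $v_1,v_2,v_3$ are new vertices.

We check that different splittings are compatible. Let $v'\in S$ be adjacent to $v$.

- If $v$ is not a cut point of $v'$, then splitting $v'$ only renames $v'$ in $\operatorname{lk}(v)$.
- If $v$ is a cut point of $v'$, then by (2) the vertex $v'$ lies in exactly one $L_i$ and in none of the disks $D_{ij}$. Splitting $v'$ changes only the star of $v'$ in $L_i$, and we give the new tetrahedra color $i$.

In both cases the coloring and the disks of $v$ survive, so $v$ can still be split.

Let $M_m$ be the result of splitting all vertices of $S$. It does not depend on the order of the splittings, because its facets are always the following.

1. The facets of $Q$, with each $v\in S$ replaced by the copy $v_i$ given by the color of that facet at $v$.
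2. The facets of $\{v_i,v_j\}*D_{ij}$, with the cut point $a$ replaced by $a_h$, where $h$ indexes the arc at $a$ that contains $v$. This arc is unique by (2).
3. The facets of $\{v_1,v_2,v_3\}*Y$.

### 4.2. The links are spheres

**Lemma 6.** *If only $v\in S$ has been split, then each $v_i$ has a PL 3-sphere as its link.*

*Proof.* Write $\{i,j,l\}=\{1,2,3\}$, $X_i\cap X_j=\{a\}$ and $X_i\cap X_l=\{a'\}$. By (3),
$$\operatorname{lk}(v_i)=L_i\cup (v_j*D_{ij})\cup (v_l*D_{il})\cup(\{v_j,v_l\}*Y).$$
Close the arc $X_i$ to a cycle $X_i^+$ by adding the path $a,v_j,v_l,a'$. In the sphere $X_i^+*Y$, the subcomplexes
$$B_u=R_{u,i}\cup (v_j*E_{a,u})\cup (v_l*E_{a',u}),\qquad u\in U,$$
are balls by Lemma 4, and their interiors are disjoint. The link of $v_i$ is obtained by replacing each $B_u$ with the ball $u*\partial B_u$. ∎

**Lemma 7.** *Let $w\in J$. If exactly the vertices of the class opposite to $w$ have been split, then $w$ has a PL 3-sphere as its link.*

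*Proof.* The split vertices adjacent to $w$ are the apexes of $\operatorname{lk}(w)$. Let $v$ be one of them, and let $u$ denote $w$ as an apex of $\operatorname{lk}(v)$. The three disjoint circles $\gamma_{ij}=\partial E_{a,u}$ divide the torus $T=\operatorname{lk}(vw)$ into annuli $A_1,A_2,A_3$. In $\operatorname{lk}(w)$, splitting $v$ replaces $v*T$ with
$$\bigcup_i v_i*A_i\;\cup\;\bigcup_{i<j}\{v_i,v_j\}*\gamma_{ij}.$$

Subdivide each edge $v_iv_j$ at its midpoint. The displayed complex becomes a cyclic union of three balls, the stars of the $v_i$, glued along disjoint disks bounded by the $\gamma_{ij}$. Its boundary is $T$. It is therefore a solid torus with meridian $\gamma_{12}$.

By Lemma 5, the same essential curve bounds a disk in the strip $R'$. Two solid tori with the same boundary and the same meridian are PL homeomorphic relative to the boundary. Applying this to every apex shows that the new link of $w$ is PL homeomorphic to the join of its two cycles. ∎

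**Lemma 8.** *Suppose some vertices of $S$ have been split, and $z$ is a vertex whose link is a PL 3-sphere. Let $v\in S$ be unsplit, with $v\neq z$, and suppose $z$ is not an apex of $\operatorname{lk}(v)$. Then the link of $z$ remains a PL 3-sphere when $v$ is split.*

*Proof.* We may assume that $z$ and $v$ are adjacent. Then $\Sigma=\operatorname{lk}(vz)$ is a 2-sphere. Let $\Sigma_i$ be its part of color $i$. It suffices to show that the ball $v*\Sigma$ in $\operatorname{lk}(z)$ is replaced by a ball with the same boundary.

If $z$ lies in none of the disks $D_{ij}$, then $v$ is only renamed.

If $z$ is the cut point in $D_{ij}$, then its link $C$ in that disk is a circle dividing $\Sigma$ into the disks $\Sigma_i$ and $\Sigma_j$. The replacement is the ball $\{v_i,v_j\}*C$, with the balls $v_i*\Sigma_i$ and $v_j*\Sigma_j$ attached along the disks $v_i*C$ and $v_j*C$.

If $z\in Y$, then its links in the three disks are arcs $\alpha_{ij}$. They meet only in their endpoints, which are the neighbors $z^-$ and $z^+$ of $z$ in $Y$. These arcs divide $\Sigma$ into the disks $\Sigma_1,\Sigma_2,\Sigma_3$. To build the replacement, start with the two tetrahedra $\{v_1,v_2,v_3,z^\pm\}$. Then attach the three balls $\{v_i,v_j\}*\alpha_{ij}$, and finally the three balls $v_i*\Sigma_i$. Each attachment is along a disk, so the result is a ball. ∎

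### 4.3. Finishing the proof

*Proof of Lemma 2.* We may choose the order of the splittings separately for each vertex of $M_m$. For a vertex $v_i$, split $v$ first and apply Lemmas 6 and 8. For $w\in J$, split the opposite class first and apply Lemmas 7 and 8. In both cases the hypothesis about apexes in Lemma 8 holds at every later step. Hence $M_m$ is a closed combinatorial 4-manifold.

Next we show that it is simply connected. Any three vertices of classes $14$, $24$ and $34$ span a triangle. To see this, note that two values of $t_{12}$ satisfy (T) with the given $t_{14}$ and $t_{24}$. They differ by $2$, so one of them is congruent to $t_{34}$ modulo $4$. In the link of that vertex, the given three vertices are an edge of $Y$ and an apex, and these span a triangle by (1). Thus $J$ spans the join of three nonempty discrete sets, which is simply connected.

Every facet of $M_m$ meets $J$. So $M_m$ is connected, and every edge loop is homotopic to one with no two consecutive vertices outside $J$. The neighbors of $v_i$ in $J$ are the vertices of $Y$ and the apexes. They span a connected subgraph of $\operatorname{lk}(v_i)$, since $Y$ is a cycle there and each apex is joined to it. The loop can therefore be pushed off each $v_i$ and into $J$.

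It remains to count faces. There are $9m+3m=12m$ vertices. Each of the $3m$ splittings adds $3\cdot3m+2m=11m$ facets, so $f_4=6m^3+33m^2$. The edges are:

- $3m^2$ edges within $J$;
- $9m\,(2m+m/2)$ edges from the vertices $v_i$ to $J$;
- $3m^2+9m$ edges between copies of distinct vertices of $S$, since each edge to a cut point is doubled;
- $9m$ edges $v_iv_j$.

Their total is $\tfrac{57}{2}m^2+18m$. ∎

## 5. Full proof of Lemma 3

Fix $k\ge1$ and put $r=k+1$. We first place a complex with the required torsion in an $r$-dimensional grid, and then thicken its faces to handles. The presentation of $G$ is a variant of the repeated doubling used by Newman [9], who credits it to Speyer. The last step uses his observation that identifying faces of dimension less than $k$ preserves the torsion in $H_k$. The subdivision in Section 5.3 is an instance of the Cayley trick [3].

### 5.1. A complex in a grid

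For a properly colored complex, the *pattern* of a face is its set of colors.

**Lemma 9.** *There is $s_0=s_0(k)$ such that for every nontrivial finite abelian group $G$ there is a connected $(k+1)$-complex $K$ with $H_k(K)_T\cong G$ and the following additional structure. It has a proper coloring with at most $s_0$ colors. Each vertex $p$ has a position $c(p)\in\{1,\dots,n\}^r$, where $n=O((\log|G|)^{1/r})$. Moreover:*

*(a) a vertex is determined by its color and position;*

*(b) if two faces have the same pattern, then the positions of their vertices, matched by color, differ by a single vector in $3\mathbb Z^r$.*

*Proof.* Let $q=\sum_{i<e}b_i2^i$ be a binary expansion. The group $\mathbb Z/q$ has generators $x_0,\dots,x_e,y_0,\dots,y_e$ and relations
$$x_{i+1}=2x_i,\qquad y_{i+1}=y_i+b_ix_i,\qquad y_0=y_e=0.$$
Take such a presentation for each factor in a decomposition of $G$ into nontrivial cyclic groups.

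Represent the generators by disjoint copies of $\partial\Delta^{k+1}$. For a relation involving $j$ generators, take a $(k+1)$-sphere with $j$ open disks removed. Attach its boundary spheres to the generators by maps whose degrees are the coefficients of the relation. Using simplicial mapping cylinders, we can triangulate each such piece so that the generator spheres form an induced subcomplex. Only finitely many types of piece occur. Finally, join consecutive cyclic factors by edges.

Relative to the generator spheres, $H_{k+1}$ has a basis indexed by the relations, and $H_k$ is free. The long exact sequence of the pair therefore gives $H_k(K)_T\cong G$.

The vertices of $K$ can be grouped into a sequence of $O(\log|G|)$ stages of bounded size so that every face lies in two consecutive stages. Place the stages along a Hamiltonian path of the grid $\{1,\dots,n\}^r$. Let the color of a vertex record its number within its stage and its position modulo $3$. This gives (a). The positions of two adjacent vertices differ by a vector in $\{-1,0,1\}^r$, and this vector is determined by their colors. This gives properness and (b). ∎

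### 5.2. Thickening a ball

Fix any $s\ge\max(s_0,2k+3)$, and regard the colors as elements of $[s]=\{1,\dots,s\}$. Give $\Delta^{[s]}\times\Delta^{[s]}$ its staircase triangulation, whose vertices are the pairs $\nu=(i,j)$. Choose vectors $\ell_\nu\in\mathbb Z^r$, any $r$ of which are linearly independent.

Let $I=(I_\nu)$ be a family of nondegenerate compact intervals. For a simplex $\psi$ of the staircase triangulation, define
$$\operatorname{Cay}(\psi,I)=\operatorname{conv}\{(e_\nu,\,t\ell_\nu):\nu\in\psi,\ t\in I_\nu\}\subset\mathbb R^{s^2}\times\mathbb R^r,$$
where the $e_\nu$ are the standard basis vectors. For a subcomplex $B$, let $\operatorname{Cay}(B,I)$ be the union of these polytopes over $\psi\in B$. It projects onto $B$, and the fibers are zonotopes. Contracting each fiber to its center shows that the projection is a homotopy equivalence.

Call a triangulated ball *constructible* if it is a simplex, or if it is the union of two constructible balls meeting in a constructible ball of one dimension less. Shellable balls are constructible.

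**Lemma 10.** *If $B$ is a constructible ball whose interior faces all have at least $r$ vertices, then $\operatorname{Cay}(B,I)$ is a PL ball of dimension $\dim B+r$.*

*Proof.* If $B$ is a simplex, it has at least $r$ vertices, so $\operatorname{Cay}(B,I)$ is a convex polytope of the stated dimension.

Otherwise write $B=B_1\cup B_2$ as in the definition. The interior faces of $B_1$, $B_2$ and $B_1\cap B_2$ are interior faces of $B$. By induction, all three thickenings are balls of the expected dimensions. Each top-dimensional polytope over $B_1\cap B_2$ is a facet of exactly one polytope over $B_1$ and of exactly one over $B_2$. So $\operatorname{Cay}(B,I)$ consists of two balls glued along a common boundary ball. ∎

For a nonempty $\sigma\subset[s]$ with $|\sigma|\le k+2$, put
$$h_\sigma=\Delta^\sigma\times\Delta^{[s]\setminus\sigma},\qquad g_\sigma=\partial\Delta^\sigma\times\Delta^{[s]\setminus\sigma}.$$

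**Lemma 11.** *The set $\operatorname{Cay}(h_\sigma,I)$ is a PL ball of dimension $s+k-1$. If $|\sigma|\ge2$, then $\operatorname{Cay}(g_\sigma,I)$ is a PL manifold of dimension $s+k-2$, with boundary, contained in the boundary of that ball.*

*Proof.* The staircase triangulation of a product of two simplices is shellable. Let $\Gamma$ be a union of some, but not all, facets of a simplex. Adding these facets one at a time shows by induction that $\Gamma\times\Delta^{[s]\setminus\sigma}$ is a constructible ball.

An interior face of this ball, or of $h_\sigma$, projects onto all of $[s]\setminus\sigma$. It therefore has at least $s-k-2\ge r$ vertices, and Lemma 10 applies. This proves the first claim.

For the second, let $\Gamma_i$ be the star of $i\in\sigma$ in $\partial\Delta^\sigma$. The points of $\operatorname{Cay}(g_\sigma,I)$ at which the $i$th barycentric coordinate of the first factor is positive form an open set. This set is also open in the ball $\operatorname{Cay}(\Gamma_i\times\Delta^{[s]\setminus\sigma},I)$. These open sets cover $\operatorname{Cay}(g_\sigma,I)$, so it is a manifold. It lies over the boundary of $h_\sigma$, and hence in the boundary of $\operatorname{Cay}(h_\sigma,I)$. ∎

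### 5.3. Building the manifold

*Proof of Lemma 3.* Let $Z$ be the complex of patterns of faces of $K$. Choose an odd integer $T=O(n)$ larger than every $2|\langle\ell_\nu,c(p)\rangle|$. Let $I^0$ assign the interval $[-T,T]$ to every $\nu$.

For a face $F$ of $K$ and a pair $\nu=(i,j)$ with $i$ a color of $F$, let $p$ be the vertex of $F$ of color $i$. Put
$$\tau^F_\nu=2\langle\ell_\nu,c(p)\rangle,\qquad I^F_\nu=[\tau^F_\nu-1,\ \tau^F_\nu+1].$$

**The ambient triangulation.** We subdivide $\bigcup_{\sigma\in Z}\operatorname{Cay}(h_\sigma,I^0)$. Given a simplex $\psi\in h_\sigma$, choose a face $F$ with pattern $\sigma$. Give the point $(e_\nu,t\ell_\nu)$, for $\nu\in\psi$ and odd $t\in[-T,T]$, the height $(t-\tau_\nu^F)^2$. Take the resulting regular subdivision of $\operatorname{Cay}(\psi,I^0)$.

By Lemma 9(b), another choice of $F$ or of $\sigma$ translates all the relevant positions by one vector $x$. This changes the heights by $-4\langle t\ell_\nu,x\rangle$ plus a function of $\nu$, which is an affine function on $\operatorname{Cay}(\psi,I^0)$. The subdivision is therefore independent of these choices, and the subdivisions agree on common faces.

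The minimum height is attained exactly at $t=\tau_\nu^F\pm1$. Hence $\operatorname{Cay}(\psi,I^F)$ is a cell for every face $F$ with pattern $\sigma$. Triangulate this polytopal complex without adding vertices. It then has at most $s^2(T+1)=O(n)$ vertices.

**The blocks.** Let $W$ be the subcomplex formed by the following blocks:

- $\operatorname{Cay}(h_\sigma,I^0)$, for each nonempty $\sigma\in Z$ with $|\sigma|\le k$;
- $\operatorname{Cay}(h_\sigma,I^F)$, for each face $F$ of $K$ with $k+1$ or $k+2$ vertices, where $\sigma$ is its pattern.

Add the blocks in order of increasing $|\sigma|$. We claim that a new block $\operatorname{Cay}(h_\sigma,I)$ meets the earlier ones exactly in $A=\operatorname{Cay}(g_\sigma,I)$.

The set $A$ lies in the earlier blocks that correspond to the proper faces. Any other point of the new block lies over the interior of a simplex $\psi$ whose first coordinates are exactly $\sigma$. It could therefore belong only to an earlier block with the same pattern.

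Suppose it lies in the blocks of both $F$ and $F'$. The cells $\operatorname{Cay}(\psi,I^F)$ and $\operatorname{Cay}(\psi,I^{F'})$ then share a face that has a vertex over every $\nu\in\psi$. Thus $|\tau^F_\nu-\tau^{F'}_\nu|\le2$ for all these $\nu$. By Lemma 9(b), this difference is $2\langle\ell_\nu,x\rangle$ for a single $x\in3\mathbb Z^r$, so it is zero. Since $|\psi|\ge|\sigma|\ge r$, we obtain $x=0$. Lemma 9(a) now gives $F=F'$, which proves the claim.

Each top-dimensional simplex of $A$ lies over a facet $\Delta^{\sigma\setminus\{i\}}\times\Delta^{[s]\setminus\sigma}$ of $h_\sigma$. This facet belongs only to $h_\sigma$ and $h_{\sigma\setminus\{i\}}$. The simplex therefore lies in exactly two top-dimensional simplices of the ambient triangulation, one of which is in the new block. So $A$ lies in the boundary of the union of the earlier blocks.

By Lemma 11, each step glues two PL manifolds along a common codimension-zero submanifold of their boundaries. Hence $W$ is a combinatorial manifold with boundary, of dimension $s+k-1$. Since $s$ may be any sufficiently large integer, every sufficiently large dimension occurs.

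**The homology.** Let $\overline K$ be the CW complex obtained from $K$ by identifying faces of dimension less than $k$ that have the same pattern. Its cells correspond to the blocks of $W$.

Projecting each block to the factor $\Delta^\sigma$ defines a map $W\to\overline K$. It is a homotopy equivalence from each block to its simplex, and from each attaching region to the boundary of that simplex. By induction on the blocks and the gluing lemma, it is a homotopy equivalence.

The torsion of $H_k$ is the torsion of the cokernel of $\partial_{k+1}$, and this boundary map is the same for $K$ and $\overline K$. Therefore $H_k(W)_T\cong G$. ∎

## 6. A remark about homeomorphism types

Theorem 1 prescribes only the Betti number. It also determines the order of the minimum number of vertices for a standard family of topological manifolds.

**Corollary 3.** *The least number of vertices of a combinatorial manifold homeomorphic to the connected sum of $g$ copies of $\mathbb{CP}^2\#\overline{\mathbb{CP}^2}$ is $\Theta(g^{1/3})$.*

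*Proof.* The lower bound is Kühnel's. For the upper bound, take a simply connected $M$ with $b_2(M)=g-1$ and $O(g^{1/3})$ vertices. The manifold
$$M\#\overline M\#\mathbb{CP}^2\#\overline{\mathbb{CP}^2}$$
has an odd, indefinite intersection form of rank $2g$ and signature zero. This form is $g\langle1\rangle\oplus g\langle-1\rangle$. The Kirby–Siebenmann invariant vanishes because the manifold is PL, so Freedman's classification [2] gives the required homeomorphism. ∎

Products can be triangulated using the product of the vertex sets. The manifolds $M_m\times S^{d-4}$ therefore show that in every fixed dimension $d\ge5$, too, the largest second Betti number of a closed $d$-manifold on $n$ vertices is $\Theta(n^3)$.

## 7. Concluding remarks and open problems

The bounds on $V(b)$ differ by a factor of about $3.07$. We do not know whether Kühnel's inequality is asymptotically an equality. Our construction also uses the parity condition (P) in an essential way, and we have not found a substitute for it in higher dimensions.

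**Question 1.** For each $k\ge3$, are there closed combinatorial $2k$-manifolds on $n$ vertices with $\Omega(n^{k+1})$ facets?

The manifold $M_m$ has the same Euler characteristic as a smooth complex surface of degree $m$ in $\mathbb{CP}^3$. We have not computed its intersection form.

**Question 2.** Is $M_m$ homeomorphic to that surface?

Finally, the value of $d_0$ given by our proof of Theorem 2 is large, growing at least exponentially with $k$. Poincaré duality places no restriction on the torsion of $H_k$ once $d\ge2k+2$.

**Question 3.** Does Theorem 2 hold with $d_0=2k+2$?
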